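\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{crl}[thm]{Corollary}
\def\C{\mathbb C}\def\R{\mathbb R}\def\Z{\mathbb Z}\def\Q{\mathbb Q}
\def\cC{\mathcal C}\def\cS{\mathcal S}\def\cF{\mathcal F}\def\cK{\mathcal K}
\def\al{\alpha}\def\be{\beta}\def\de{\delta}\def\ep{\epsilon}\def\io{\iota}
\def\la{\lambda}\def\om{\omega}\def\si{\sigma}\def\ze{\zeta}\def\vph{\varphi}
\def\dbar{\bar\partial}\def\lra{\longrightarrow}
\def\lr#1{\langle#1\rangle}
\def\GW{\textnormal{GW}}\def\sgn{\textnormal{sgn}}
\def\Re{\textnormal{Re}\,}\def\Im{\textnormal{Im}\,}\def\im{\textnormal{im}\,}

\begin{document}

\title{A Realization Theorem for Gromov-Witten Invariants\\ of Symplectic Six-Manifolds}
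\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We show that, in the Calabi-Yau classes of a compact simply connected symplectic $6$-manifold, the Gromov-Witten invariants are the only restriction on isolated pseudo-holomorphic curves of bounded area. A finite collection of such curves is the complete list of curves of some tame almost complex structure if and only if its contributions add up to the invariants. This holds in all genera and all homology classes at once. In particular, if the invariants of a simply connected symplectic Calabi-Yau threefold vanish up to a given area, then some tame almost complex structure has no curves up to that area. We also show that, after a universal triangular change of variables, the invariants are actual numbers of embedded curves, with no cancellation. The proof removes pairs of curves of opposite signs without creating new ones. It uses convex integration, an explicit Cauchy-Riemann operator, and a reflection principle for pseudo-holomorphic currents.
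\end{abstract}

\tableofcontents

\section{Introduction}

A nonzero Gromov-Witten invariant of a symplectic manifold forces every tame almost complex structure $J$ to have a $J$-holomorphic curve. This paper concerns the converse. Can the curves that GW-invariants do not detect be avoided? Can $J$ be chosen so that virtual counts of curves become actual ones?

These questions are most natural in real dimension~$6$, where Gopakumar and Vafa~\cite{GV} predicted that GW-invariants are assembled from integer counts of curves. Zinger~\cite{Z} showed that a generic $J$ is ideal in the Fano classes, in the sense that the predicted integers are signed counts of embedded curves. The Calabi-Yau classes are harder because of multiple covers. In these classes, integrality was proved by Ionel-Parker~\cite{IP} and vanishing in large genus by Doan-Ionel-Walpuski~\cite{DIW}. A generic $J$ has finitely many curves in each such class by Wendl~\cite{W} and Doan-Walpuski~\cite{DW}. These curves undergo bifurcations as $J$ varies, some of which are described by Bai-Swaminathan~\cite{BS}. All of these results pass from the curves of a given $J$ to the invariants. They do not determine which collections of curves occur.

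Our main result, Theorem~\ref{main_thm}, determines these collections on every simply connected symplectic $6$-manifold, up to any area. It implies a vanishing criterion, Corollary~\ref{van_crl}, and an enumerative version of the structure theorem of~\cite{IP}, Theorem~\ref{enum_thm}. The almost complex structures we construct are smooth and tame. They depend on the area bound and need not be compatible with the symplectic form.

\subsection{A realization theorem for GW-invariants}

Let $(X,\om)$ be a compact connected symplectic $6$-manifold. Almost complex structures are smooth unless stated otherwise. A \textsf{$J$-curve} is the image $C$ of a simple $J$-holomorphic map from a compact connected Riemann surface, of any genus. Its \textsf{area} is $\om(C)$. For $E>0$ and $\om$-tame $J$, let
$$\cC_E(J)=\big\{J\textnormal{-curves }C:~\om(C)\le E,~\lr{c_1(TX),C}\le0\big\}.$$
If $c_1(TX)=0$, this is the set of all $J$-curves of area at most~$E$. We call $\be\in H_2(X;\Z)$ a \textsf{Calabi-Yau class} if $\om(\be)>0$ and $\lr{c_1(TX),\be}=0$. Such a class has a GW-invariant $\GW_{g,\be}(X)\in\Q$ in each genus~$g$.

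\begin{dfn}
An \textsf{$E$-isolated curve} is a compact connected embedded surface $C\subset X$ in a Calabi-Yau class of area at most~$E$, together with an $\om$-tame almost complex structure $J_C$ on a neighborhood of~$C$ such that $C$ is the only $J_C$-curve of area at most~$E$ in this neighborhood.
\end{dfn}

The stable maps of area at most $E$ with image $C$ are then open and closed in the moduli space of stable maps. They thus make a contribution $\GW_{g,\be}(C)\in\Q$, which vanishes unless $\be$ is a multiple of~$[C]$. It depends only on the germ of~$J_C$. More generally, the total contribution of the curves in a compact region is unchanged by a deformation of $J$ during which none of them touches the boundary; see \cite[Section~2]{IP}. We say that $J$ \textsf{extends} a collection $\cS$ of $E$-isolated curves if $J=J_C$ near each $C\in\cS$.

\begin{thm}\label{main_thm}
Suppose $(X,\om)$ is a compact simply connected symplectic $6$-manifold, $E>0$, and $\cS$ is a finite collection of disjoint $E$-isolated curves. The following are equivalent:
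\begin{enumerate}[label=(\alph*)]
\item there is an $\om$-tame $J$ on $X$ extending $\cS$ such that $\cC_E(J)=\cS$;
\item for every $g\ge0$ and every Calabi-Yau class $\be$ with $\om(\be)\le E$,
$$\GW_{g,\be}(X)=\sum_{C\in\cS}\GW_{g,\be}(C).$$
\end{enumerate}
\end{thm}

No transversality is required of the curves in $\cS$ or of their covers. The case $\cS=\emptyset$ gives the following.

\begin{crl}\label{van_crl}
Let $(X,\om)$ be a compact simply connected symplectic $6$-manifold with $c_1(TX)=0$. There is an $\om$-tame $J$ with no $J$-curves of area at most $E$ if and only if $\GW_{g,\be}(X)=0$ for all $g$ and all $\be$ with $0<\om(\be)\le E$. Thus,
$$\sup_J\,\inf\big\{\om(C):C\textnormal{ is a $J$-curve}\big\}
=\inf\big\{\om(\be)>0:\GW_{g,\be}(X)\neq0\textnormal{ for some }g\big\}.$$
\end{crl}

Theorem~\ref{main_thm} rests on an analogue of the cancellation theorem of Morse theory. We call an $\om$-tame $J$ \textsf{$E$-discrete} if $\cC_E(J)$ is a finite set of disjoint embedded curves in Calabi-Yau classes. The normal Cauchy-Riemann operator of such a curve has index~$0$. If it is invertible, the curve is \textsf{regular} and has a sign; see Section~\ref{CR_subs}. Two curves are \textsf{homotopic} if they have homotopic orientation-preserving parametrizations by the same surface.

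\begin{thm}\label{cancel_thm}
Suppose $(X,\om)$ is a compact symplectic $6$-manifold, $J$ is $E$-discrete, and $C_0,C_1\in\cC_E(J)$ are homotopic regular curves of opposite signs with $E<2\om(C_0)$. Let $Z\subset X-(C_0\cup C_1)$ be a compact embedded surface containing the other curves of $\cC_E(J)$. Then there is an $\om$-tame $J'$, equal to $J$ near~$Z$, such that
$$\cC_E(J')=\cC_E(J)-\{C_0,C_1\}.$$
\end{thm}

Cancellation of two nearby curves at a birth-death point is familiar from \cite{T} and~\cite{IP}. In Theorem~\ref{cancel_thm} the curves are far apart. We join them by a family of symplectic surfaces and change $J$ in a thin neighborhood of this family so that all its members become holomorphic. A small perturbation then destroys the whole family. The change in $J$ is not $C^0$-small, and the main task is to show that it creates no other curves of any genus. Curves close to the family are excluded by Proposition~\ref{rigid_prp}. Curves that follow the family for a while and then leave it are excluded by Proposition~\ref{limit_prp}.

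\subsection{Enumerative counts in the Calabi-Yau case}

By \cite{IP}, the GW-series of the Calabi-Yau classes is an integer combination of universal series, one for each genus. The coefficients are virtual counts of model curves. Proposition~\ref{model_prp} below provides universal series
$$F_g(u,q)=\big(2\sin(u/2)\big)^{2g-2}q+O(q^2)\in u^{2g-2}\Q[[u^2,q]]$$
such that both $F_g$ and $-F_g$ are contributions of isolated regular curves, to any order in~$q$. They determine rational numbers $m_{g,\be}(X)$ by
\begin{equation}\label{m_e}
\sum_{\be}\sum_{g\ge0}\GW_{g,\be}(X)u^{2g-2}q^{\be}
=\sum_{\be}\sum_{g\ge0}m_{g,\be}(X)F_g(u,q^{\be}),
\end{equation}
where $\be$ runs over the Calabi-Yau classes.

\begin{thm}\label{enum_thm}
Let $(X,\om)$ be a compact simply connected symplectic $6$-manifold. For every $E>0$, there is an $E$-discrete $J$ such that for all $g\ge0$ and all Calabi-Yau classes $\be$ with $\om(\be)\le E$:
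\begin{enumerate}[label=(\arabic*)]
\item there are exactly $|m_{g,\be}(X)|$ $J$-curves of genus $g$ in the class~$\be$;
\item each of them is embedded and regular, and has the sign of $m_{g,\be}(X)$.
\end{enumerate}
\end{thm}

If $\be$ is not a nontrivial multiple, $m_{g,\be}(X)$ is the Gopakumar-Vafa number. In general the two sets of numbers differ by a universal triangular transformation. We do not claim that $F_g$ equals the elementary series of~\cite{IP}.

We now deduce Theorem~\ref{enum_thm}. Choose a tame $J$ and $a_0\in(0,E)$ with $\cC_{a_0}(J)=\emptyset$. By a \textsf{model curve} we mean a curve along which $J$ has one of the germs of Proposition~\ref{model_prp}, with $d\ge E/a_0$. Suppose $a_0\le a<E$ and $\cC_a(J)$ is a finite collection $\cS$ of disjoint model curves of areas greater than~$a_0$. These curves are $E$-isolated. Let $b=\min(2a,E)$.

By Lemma~\ref{step_lmm}, we may assume that $J$ is $b$-discrete, that the curves in $\cC_b(J)-\cS$ are regular and have area greater than~$a$, and that those of the same genus and class have the same sign. The normal bundle of such a curve $C$ has degree $2g-2$. Thus there is a model germ along $C$, with the sign of~$C$, which agrees with $J$ on $TX|_C$. It is tame near~$C$. Only degree~$1$ maps to $C$ have area at most~$b$. By \cite[Section~1.2]{Z} and \cite[Theorem~3]{P}, their contribution is
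\begin{equation}\label{deg1_e}
\sgn(C)\big(2\sin(u/2)\big)^{2g-2}q^{[C]}
\end{equation}
for either germ. So the collection $\cC_b(J)$, with all germs replaced by model germs, satisfies (b) of Theorem~\ref{main_thm} with the bound~$b$. It is therefore $\cC_b(J')$ for some $J'$ extending it.

After finitely many such steps, $\cC_E(J)$ consists of model curves whose signs depend only on genus and class. Adding their contributions and comparing with~\eqref{m_e} gives Theorem~\ref{enum_thm}.

\section{Analytic Preliminaries}

We fix a Riemannian metric on~$X$. In estimates, $C$ denotes a constant which may change from line to line.

\subsection{Pseudo-holomorphic cycles}

Since we do not bound the genus, we take limits of curves as currents, following \cite{DW,DIW}. An integer rectifiable $2$-current is \textsf{$J$-holomorphic} if almost all of its oriented tangent planes are complex lines. For smooth~$J$, a closed $J$-holomorphic current is an embedded $J$-holomorphic surface with locally constant multiplicity outside a discrete set. On a compact manifold, it is a finite sum of $J$-curves. This is the regularity theorem of De~Lellis-Spadaro-Spolaor~\cite{DSS}, which extends~\cite{RT}; see \cite[Section~4]{DW}.

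A family of almost complex structures is \textsf{uniformly tame} if $|J|\le C$ and $\om(w,Jw)\ge|w|^2/C$ for all its members and a single constant~$C$.

\begin{lmm}\label{cpt_lmm}
Let $J_n$ be uniformly tame and $S_n$ be $J_n$-curves of bounded area. A subsequence converges to an integral cycle $S$, homologous to~$S_n$, on whose tangent planes $\om$ is positive. The sets $S_n$ converge to the support of $S$ in the Hausdorff distance; in particular, the support is connected. If $J_n\to J$ locally uniformly on an open set, then $S$ is $J$-holomorphic there.
\end{lmm}

\begin{proof}
On the tangent planes of $S_n$, the form $\om$ is at least a fixed positive multiple of the area form. So the masses are bounded and the Federer-Fleming theorem applies. This inequality defines a closed convex cone of $2$-vectors and thus passes to the limit.

Let $\mu(\rho)$ be the mass of $S_n$ in a small ball of radius $\rho$ about one of its points. Stokes' theorem and the isoperimetric inequality give $\mu\le C(\mu')^2$. Hence $\mu(\rho)\ge\rho^2/C$, which implies the Hausdorff convergence. For the last claim, $S$ annihilates the forms of type $(2,0)+(0,2)$ supported in the open set.
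\end{proof}

By a diagonal argument, a sequence of such limits with the same constants also has a subsequence converging both as currents and in the Hausdorff distance.

\begin{lmm}\label{stab_lmm}
Suppose $\cC_E(J)$ consists of disjoint embedded curves in Calabi-Yau classes. Let $J_n$ be uniformly tame and converge to $J$ locally uniformly outside a finite set. Then every sequence $S_n\in\cC_E(J_n)$ has a subsequence converging to a multiple of a curve in $\cC_E(J)$. If $J_n=J$ on a fixed neighborhood of these curves, then $\cC_E(J_n)=\cC_E(J)$ for large~$n$.
\end{lmm}

\begin{proof}
The limit gives no mass to a finite set, so it is a sum of $J$-curves of area at most~$E$. None of them has negative Chern number, and the total Chern number is at most~$0$. So they all lie in $\cC_E(J)$, and by connectedness there is only one. Under the last assumption, $S_n$ eventually lies in the region where $J_n=J$.
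\end{proof}

\begin{lmm}\label{allard_lmm}
Suppose tame structures $J_n$ are bounded in $C^1$ and converge uniformly to a tame~$J$. If $J_n$-curves $S_n$ converge to an embedded $J$-curve $C$ with multiplicity~$1$, then $S_n$ is eventually the graph of a normal vector field along~$C$, and these vector fields tend to $0$ in~$C^1$.
\end{lmm}

\begin{proof}
Let $g_n$ be the symmetric part of $\om(\cdot,J_n\cdot)$. In a coordinate ball of radius~$\rho$, the constant Hermitian form of $(g_n,J_n)$ at the center calibrates $S_n$ up to a factor $1+C\rho$. So $S_n$ minimizes $g_n$-area in this ball up to such a factor, with $C$ independent of~$n$. The $g_n$-area form of $S_n$ is the restriction of~$\om$, so the area measures converge to that of~$C$. The excess on small balls is therefore small for large~$n$. The $\ep$-regularity theorem for almost minimal currents of multiplicity one \cite{Bo,DS} now gives graphs with a uniform $C^{1,\al}$ bound.
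\end{proof}

\subsection{Generalized Cauchy-Riemann operators}\label{CR_subs}

Let $(\Sigma,j)$ be a compact connected Riemann surface of genus~$g$, with canonical bundle $K$ and an area form $\si$ of total area~$1$. Let $V\lra\Sigma$ be a complex vector bundle of rank $2$ and degree $2g-2$. A \textsf{CR-operator} on $V$ is the sum of a $\dbar$-operator and a real-linear operator of order~$0$. It has index~$0$. The \textsf{sign} of an invertible CR-operator is given by the mod~$2$ spectral flow to a complex-linear operator. Solutions of CR-operators and of their adjoints satisfy unique continuation, by the Carleman Similarity Principle \cite[Theorem~2.2]{FHS}.

We identify $K$-valued $(0,1)$-forms with $2$-forms, so that $\dbar\al=d\al$ for $\al\in\Gamma(K)$. For $\la\in\R$, define a CR-operator on $\C\oplus K$ by
\begin{equation}\label{model_e}
D^{\la}(f,\al)=\big(\dbar f+\bar\al,~d\al+\textnormal{i}\la(\Im f)\si\big).
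\end{equation}
The use of an anti-linear term to cut down the kernel is borrowed from Lee-Parker~\cite{LP}. Let $e=(1,0)$ and let $\ze$ be the projection to~$K$. For a $(0,1)$-form $\theta$ with values in $\C\oplus K$, define the real function $\lr{\ze,\theta}$ by $\Re\ze(\theta)=\lr{\ze,\theta}\si$. Stokes' theorem gives
\begin{equation}\label{cok_e}
\int_{\Sigma}\lr{\ze,D^{\la}\xi}\si=0\qquad\textnormal{for all }\xi.
\end{equation}

\begin{lmm}\label{model_lmm}
Let $\la=\pm1$.
\begin{enumerate}[label=(\arabic*)]
\item The kernel of $D^{\la}$, and of its pullback to any connected branched cover of~$\Sigma$, is~$\R e$.
\item There is a sign $\varepsilon(\la)$, depending only on $g$ and~$\la$, with the following property. If $B$ has order~$0$ and $\lr{\ze,Be}>0$, then $D^{\la}+\kappa B$ is invertible with sign $\varepsilon(\la)\,\sgn(\kappa)$ for all small $\kappa\neq0$. Furthermore, $\varepsilon(-1)=-\varepsilon(1)$.
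\end{enumerate}
\end{lmm}

\begin{proof}
Let $(f,\al)$ be in the kernel, with $f=a+\textnormal{i}b$. Then $\al=-\partial\bar f$. The real and imaginary parts of the second equation become
$$\partial\dbar b=0,\qquad \partial\dbar a+\textnormal{i}\la b\si=0.$$
So $b$ is constant. If $\la\neq0$, integration gives $b=0$, and then $a$ is constant. This argument applies on any cover and proves~(1).

By (1) and \eqref{cok_e}, the integral of $\lr{\ze,\cdot}$ identifies the cokernel with~$\R$. This gives the first claim in (2) for every $\la\neq0$, with a sign that is locally constant in $(j,\si,\la)$. The kernel of $D^0$ consists of the constants $f\in\C$, and $\C(0,\si)$ is a complement to its image. The perturbation $(0,(\kappa a+\textnormal{i}\la b)\si)$ maps the former space to the latter with determinant $\kappa\la$. For small $\kappa$ and~$\la$, the sign thus changes with that of~$\la$.
\end{proof}

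A nowhere zero section $e$ of $V$, a surjective complex homomorphism $\ze:V\lra K$ with $\ze(e)=0$, and a splitting of $\ze$ identify $V$ with $\C\oplus K$. We call the resulting operator $D^{\la}$ on $V$ a \textsf{model operator for $(e,\ze)$}.

\begin{lmm}\label{conn_lmm}
Two invertible CR-operators on $V$ with the same sign are joined by a path of invertible CR-operators.
\end{lmm}

\begin{proof}
We may use coefficients of class $C^{\ell}$, with $\ell$ large, and smooth the final path. Call an operator \textsf{good} if no nonzero element of its kernel has a zero.

A path $D_s$ with good endpoints can be perturbed, rel endpoints, to a path $D_s+B_s$ of good operators. If $D_s$ annihilates a nowhere zero section~$\xi_s$, this can be done with $B_s\xi_s=0$. To see this, consider the tuples $(B,s,z,\xi)$ with $0<s<1$ and
$$\xi\neq0,\qquad (D_s+B_s)\xi=0,\qquad \xi(z)=0.$$
The variation of $B_s\xi$ is arbitrary on the open set where $\xi\neq0$, or in the second case where $\xi\notin\R\xi_s$. The latter set is nonempty, since $\xi=h\xi_s$ with $h$ real would force $h$ to be constant and hence zero. An element annihilating the image of the linearized equations solves the adjoint equation on $\Sigma-z$ and vanishes on this open set, so it is zero. The tuples thus form a Banach manifold. Its projection to $B$ has index $1+2-4<0$, and the Sard-Smale theorem gives the claim.

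Let $D$ be good, with kernel of dimension $k\ge1$. A basis of the kernel is pointwise independent, so every homomorphism from the kernel to the cokernel is induced by an operator of order~$0$. Finite-dimensional reduction is then a submersion from a neighborhood of $D$ to the real $k\times k$ matrices. Hence the invertible operators near $D$ form exactly two local components, and these have opposite signs. The two components of the space of invertible operators adjacent to $D$ therefore stay the same along any path of good non-invertible operators.

Any two good non-invertible operators are joined by such a path. Indeed, nowhere zero sections of $V$ are all homotopic, and the operators annihilating a given one form a nonempty affine space, so the second case above applies. Finally, any invertible operator is joined to a model operator by a path of good operators. Its component is adjacent to the first non-invertible operator on this path. So there are exactly two components.
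\end{proof}

\subsection{Fibered almost complex structures}

An almost complex structure on an open subset of $\Sigma\times\R^4$ is \textsf{fibered} if it preserves the vertical bundle $V=0\oplus\R^4$ and induces the given orientation on~$T\Sigma$. It then has the form
$$J(w,h)=\big(jw,\,Ih+2I\eta(w)\big),\qquad w\in T\Sigma,~h\in\R^4.$$
Here $j$ and $I$ are complex structures, $\eta$ is anti-linear, and all three depend on the point of $\Sigma\times\R^4$. We write $J=(j,I,\eta)$. For fixed $j$ and~$I$, tameness is an open convex condition on~$\eta$. The graph of $y:\Sigma\lra\R^4$ is $J$-holomorphic if and only if
$$\cF_J(y)\equiv\tfrac12\big(dy+I\circ dy\circ j\big)+\eta=0.$$

\begin{lmm}\label{graph_lmm}
If $J$ is fibered, every $J$-curve of degree $1$ over $\Sigma$ is the graph of a smooth map.
\end{lmm}

\begin{proof}
The projection $p$ from the normalization to $\Sigma$ is nonconstant. Its differential is complex-linear for a smooth complex structure on $p^*T\Sigma$. By the Carleman Similarity Principle, every point is isolated in its fiber and has positive local degree, which equals $1$ only where $dp$ is invertible. So $p$ is a diffeomorphism.
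\end{proof}

The next lemma will let us make a symplectic plane complex by changing only~$\eta$.

\begin{lmm}\label{H_lmm}
Let $J$ be an $\om$-tame complex structure on a symplectic vector space, and let $P$ be a symplectic $2$-plane. There are a complex structure $j$ on $P$ and a $J$-invariant complement $H$ to~$P$, depending smoothly on $(J,P)$, such that $Jp-jp\in H$ for all $p\in P$ and $j\oplus J|_H$ is $\om$-tame.
\end{lmm}

\begin{proof}
Let $b=\om(\cdot,J\cdot)$. Let $j$ be the positive rotation by $\pi/2$ for the symmetric part of~$b|_P$. It preserves both $b|_P$ and $\om|_P$. Put
$$H=\big\{h:~\om(p',Jh)+\om(h,jp')=0~~\forall\,p'\in P\big\}.$$
Taking $p'=h$ shows that $H\cap P=0$, so $H$ is a complement. Replacing $p'$ by $jp'$ shows that $JH=H$. For $h=Jp-jp$, the defining expression equals $-b(p',jp)-b(jp',p)=0$. Finally, for $p\in P$ and $h\in H$,
$$\om(p+h,jp+Jh)=\om(p,jp)+\om(h,Jh).\qedhere$$
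\end{proof}

\subsection{Model curves}

\begin{prp}\label{model_prp}
For each $g\ge0$ there is a series $F_g(u,q)=(2\sin(u/2))^{2g-2}q+O(q^2)$ with the following property. For every $(\Sigma,j)$ of genus~$g$, every $d\ge1$, and each sign $\pm$, there is an almost complex structure near a section of $\C\oplus K$ for which this section is a regular curve of sign~$\pm$, is the only curve of degree at most~$d$, and contributes $\pm F_g$ modulo~$q^{d+1}$.
\end{prp}

\begin{proof}
For a real polynomial $\vph$ of degree at most~$2$, let $J_{\vph}$ be the fibered structure on the total space of $\C\oplus K$ whose holomorphic sections are the solutions of
\begin{equation}\label{phi_e}
D^1(f,\al)+\big(0,\vph(\Re f)\si\big)=0.
\end{equation}
The projection to $\Sigma$ is holomorphic, so $J_{\vph}$-curves are solutions on branched covers. For small~$\vph$, these structures are tamed on any fixed disk bundle by one symplectic form \cite[Section~3]{DW}. We claim that, for small~$\vph$, every $J_{\vph}$-curve of degree at most $d$ in the unit disk bundle is a constant section $ae$ with $\vph(a)=0$.

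Otherwise there are $\vph_n\to0$ and such curves $S_n$ which are not constant sections. Let $a_n$ be the mean of $\Re f$ on $S_n$ with respect to~$\si$. Let $\rho_n>0$ be the largest fiberwise distance from $S_n$ to~$a_ne$. By \eqref{cok_e} on the cover, $\vph_n(\Re f)$ has mean zero, so $\vph_n(a_n)=o(\rho_n)$. The curve $(S_n-a_ne)/\rho_n$ solves \eqref{phi_e} for the polynomial $\vph_n(a_n+\rho_nx)/\rho_n$, which tends to~$0$. By Lemmas~\ref{cpt_lmm} and~\ref{model_lmm}(1), a subsequence converges to a multiple of a single section~$ae$. The condition on the mean gives $a=0$, while Hausdorff convergence gives $|a|=1$. This proves the claim.

Each simple root $a\in(-1,1)$ of a small $\vph$ thus gives an isolated curve. It is regular of sign $\varepsilon(1)\,\sgn(\vph'(a))$ by Lemma~\ref{model_lmm}(2). By deformation invariance, its contribution modulo $q^{d+1}$ depends only on $g$ and this sign. The two contributions are opposite, because $\kappa(x^2-\mu)$ has one root of each type for $\mu>0$ and none for $\mu<0$. The positive contributions for different $d$ are compatible and define~$F_g$. Its first term is given by~\eqref{deg1_e}.
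\end{proof}

\section{Proof of Theorem~\ref{main_thm}}

We first reduce Theorem~\ref{main_thm} to Theorem~\ref{cancel_thm}.

\begin{lmm}\label{step_lmm}
Let $X$, $E$, and $\cS$ be as in Theorem~\ref{main_thm}, and let $0<a<b\le\min(2a,E)$. Suppose some tame $J$ extends $\cS$ and has $\cC_a(J)\subset\cS$. Then there is a $b$-discrete $J$ extending $\cS$ such that the curves in $\cC_b(J)-\cS$ are regular, have area greater than~$a$, and have the same sign whenever they have the same genus and class.
\end{lmm}

\begin{proof}
Choose a closed neighborhood $U$ of the curves of $\cS$ containing no other $J$-curve of area at most~$E$. A small perturbation of $J$ outside $U$ does not change $\cC_a(J)$, by Lemma~\ref{stab_lmm}. We choose it generically. By standard transversality for simple curves (\cite[Chapters~3,6]{MS}, \cite{OZ}), the curves not contained in $U$ then have nonnegative Chern numbers. Those with Chern number $0$ are regular, embedded, and disjoint from each other and from the curves of~$\cS$.

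The curves in $\cC_b(J)-\cS$ have area greater than $a\ge b/2$. If there were infinitely many, Lemma~\ref{stab_lmm} would give a sequence of distinct ones converging to a multiple of some $C\in\cC_b(J)$. They are not contained in~$U$, so $C\notin\cS$ and the multiplicity is~$1$. By Lemma~\ref{allard_lmm}, this contradicts the regularity of~$C$. Hence $J$ is $b$-discrete.

Since $X$ is simply connected, curves of the same genus and class are homotopic. We apply Theorem~\ref{cancel_thm} with the bound~$b$, including the curves of $\cS$ in~$Z$, until no pair of opposite signs remains.
\end{proof}

If (a) of Theorem~\ref{main_thm} holds, the image of every stable map in a Calabi-Yau class of area at most $E$ is a curve of~$\cS$. This gives~(b).

Conversely, assume~(b). Some tame $J$ extends~$\cS$, and it satisfies $\cC_a(J)\subset\cS$ for small~$a$. Given such a $J$ and $a<E$, apply Lemma~\ref{step_lmm} with $b=\min(2a,E)$. Suppose $\cC_b(J)-\cS$ contains a curve of class~$\be$, and let $g$ be the least genus of such a curve. The only stable maps of genus $g$ and class $\be$ whose images are not in $\cS$ are then the embeddings of these genus~$g$ curves. They all have the same sign, which contradicts~(b). Thus $\cC_b(J)\subset\cS$, and finitely many steps give~(a).

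The rest of the paper proves Theorem~\ref{cancel_thm}. In Sections~\ref{family_subs} and~\ref{real_subs}, we replace $J$ several times by a tame structure which has the same set $\cC_E$ and equals $J$ near~$Z$. We call such a change \textsf{harmless} and keep the notation~$J$.

\subsection{A family of symplectic surfaces}\label{family_subs}

Let $\Sigma$ be a surface of the genus $g$ of~$C_0$, with an area form $\si$ of total area~$1$. Pushing $C_0$ slightly along a nowhere zero normal field gives an embedding of $\Sigma\times[-r,1+r]$ with symplectic slices, whose slice at $0$ is~$C_0$. Let $C'$ be its slice at~$1$.

The surfaces $C'$ and $C_1$ are homotopic, and by Moser's theorem they have homotopic parametrizations inducing the same area form. The space of linear symplectic embeddings $\R^2\lra\R^6$ is homotopy equivalent to~$S^5$, so the homotopy lifts to one of formal isosymplectic immersions. By Gromov's $h$-principle (\cite[Section~3.4.2]{G}, \cite[Chapter~16]{EM}), $C'$ and $C_1$ are joined by symplectic immersions. In general position, these are embeddings disjoint from~$C_0$. An isotopy of symplectic submanifolds is induced by a Hamiltonian isotopy, which here can be supported away from~$C_0$.

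Applying this isotopy, we obtain an embedding of $\Sigma\times[-r,1+r]$ with image $\widehat N$ and symplectic slices~$C_t$, where $C_0$ and $C_1$ are the given curves. We call the slices \textsf{leaves}. In general position, $\widehat N\cap Z=\emptyset$. We will decrease $r>0$ when needed. Let
$$N=\bigcup_{0\le t\le1}C_t,\qquad N^{\circ}=N-(C_0\cup C_1).$$

Lemma~\ref{H_lmm} gives a complement $H$ to the leaves along~$\widehat N$. We reparametrize $\widehat N$ so that $\partial_t\in H$. The bundle $H/\R\partial_t$ is trivial, because it is oriented of rank $3$ and the degree $2g-2$ of $H$ is even. So there are coordinates
$$(z,y)\in\Sigma\times\R^4,\qquad y=(t,v)\in\R\times\R^3,$$
near $\widehat N$ in which $C_t=\{y=te\}$, where $e=(1,0)$, and $H=V$ along~$\widehat N$. Thus
\begin{equation}\label{tame_e}
J=(j,I,\eta)\textnormal{ along }\widehat N,\qquad\textnormal{and }(j,I,0)\textnormal{ is tame along }\widehat N.
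\end{equation}

We next prescribe $J$ near $C_0$ and~$C_1$. Fix a complex isomorphism $\varpi:\Lambda^2_{\C}V\lra K$ over $\widehat N$ and put $\ze=\varpi(e\wedge\cdot)$. Choose $\la=\pm1$ with $\varepsilon(\la)=\sgn(C_0)$. For $i=0,1$, let $D_i$ be a model operator for $(e,\ze)$ on~$C_i$ with this~$\la$. Since its kernel is $\R e$, there is $M$ such that
\begin{equation}\label{M_e}
\|\xi\|_{\infty}+\|d\xi\|_4\le M\|D_i\xi\|_4\qquad\textnormal{whenever}\quad\int_{\Sigma}dt(\xi)\si=0.
\end{equation}
Choose $V$-valued $(0,1)$-forms $\nu_i$ on $C_i$ with
\begin{equation}\label{nu_e}
\lr{\ze,\nu_i}>0,\qquad|\nu_i|\le1/(8M).
\end{equation}
We scale them down so that, by Lemma~\ref{model_lmm}(2), the operators
\begin{equation}\label{ends_e}
D_0+\nu_0\otimes dt\qquad\textnormal{and}\qquad D_1-\nu_1\otimes dt
\end{equation}
are invertible with the signs of $C_0$ and~$C_1$. This is the only use of the assumption on the signs.

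\begin{lmm}\label{ends_lmm}
After a harmless change preserving \eqref{tame_e} and the restriction of $J$ to $TX|_{C_0\cup C_1}$, the structure $J$ is fibered near $\widehat N$ and its normal operators along $C_0$ and $C_1$ are~\eqref{ends_e}.
\end{lmm}

\begin{proof}
We treat $C_0$; the case of $C_1$ is the same. Consider germs along $C_0$ which agree with $J$ on $TX|_{C_0}$ and preserve $V$ along~$\widehat N$. They are the structures $J(1+Y)(1-Y)^{-1}$, where $Y$ is anti-linear, vanishes on~$C_0$, and preserves $V$ along~$\widehat N$. The normal operator is an affine function of~$Y$, and fibered germs realize all its values. By Lemma~\ref{conn_lmm}, there is thus a smooth path $J^s$ of such germs with invertible normal operators~$L_s$, such that $J^0=J$ and $J^1$ is fibered with the required operator.

Choose functions $s_n:[0,\infty)\lra[0,1]$ equal to $1$ near $0$ and to $0$ on $[1/n,\infty)$, with $|\rho s_n'(\rho)|\le1/n$. Let $J_n=J^{s_n(|y|)}$. Since $\partial_sJ^s=O(|y|)$, the $J_n$ are bounded in $C^1$ and converge uniformly to~$J$.

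Suppose there are curves $S_n\in\cC_E(J_n)-\cC_E(J)$ for infinitely many~$n$. By Lemma~\ref{stab_lmm}, a subsequence converges to a multiple of~$C_0$. The multiplicity is $1$ because $E<2\om(C_0)$. By Lemma~\ref{allard_lmm}, $S_n$ is the graph of some $y_n\not\equiv0$ tending to $0$ in~$C^1$. Expanding its equation gives
$$\big|L_{s_n(|y_n|)}y_n\big|\le C|y_n|\big(|y_n|+|dy_n|\big).$$
Let $\rho_n=\|y_n\|_{\infty}$. Then
$$\big|s_n(|y_n|)-s_n(\rho_n)\big|\,|y_n|\le n^{-1}|y_n|\log\big(\rho_n/|y_n|\big)\le\rho_n/n.$$
So $\|L_{s_n(\rho_n)}y_n\|_4=o(\|y_n\|_{W^{1,4}})$, contradicting the uniform invertibility of the~$L_s$. The change to $J_n$ is thus harmless for large~$n$.

Now $J$ is fibered near $C_0\cup C_1$ and preserves $V$ along~$\widehat N$. It can be made fibered in a thin neighborhood of $\widehat N$ by an arbitrarily $C^0$-small change, which vanishes along $\widehat N$ and on a fixed neighborhood of the curves. This is harmless by Lemma~\ref{stab_lmm}.
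\end{proof}

The complex structures along $\widehat N$ have changed only slightly, so $\varpi$ can be adjusted to them, keeping it fixed on $C_0\cup C_1$. Since $D_ie=0$, we now have along $\widehat N$
\begin{equation}\label{eta_e}
\eta=t(1-t)\nu,\qquad\nu|_{C_i}=\nu_i,
\end{equation}
for a smooth anti-linear homomorphism $\nu:T\Sigma\lra V$.

\subsection{Totally real families and reflection}\label{real_subs}

\begin{lmm}\label{real_lmm}
After a harmless change of $J$ and a change of the family and of the coordinates, all trivial near $C_0\cup C_1$ and preserving the properties above, we may assume that
\begin{equation}\label{real_e}
\nu\neq0\quad\textnormal{and}\quad e\notin\im\nu\qquad\textnormal{everywhere on }\widehat N.
\end{equation}
\end{lmm}

\begin{proof}
Define a vertical vector $e'$ by requiring its Euclidean inner product with $h\in V$ to be $\Re\varpi(h\wedge\nu)/\si$. The map $\nu\mapsto e'$ is a real-linear isomorphism, and $e'$ is orthogonal to $\im\nu$. Near $C_0\cup C_1$, the inner product of $e'$ and $e$ is positive by~\eqref{nu_e}.

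We first arrange that $e'\notin\R_{\le0}e$. This excludes a closed ray $R$ in the $4$-dimensional space of values of~$\eta$. After a small harmless perturbation, $\eta$ meets $R$ at only finitely many points of~$N^{\circ}$. Near such a point~$x$, trivialize so that $R$ is constant. By \eqref{tame_e}, the segment from $0$ to $\eta(x)$ has a compact convex neighborhood $\Omega$ of tame values. The set $\Omega-R$ is star-shaped about any of its points on the opposite ray. So on an arbitrarily small ball about $x$ in $N^{\circ}$ we can replace $\eta$ by a map to $\Omega-R$, without changing it near the boundary. We extend this change to a small ball in $X$ by a cutoff. The resulting structures are uniformly tame, so the change is harmless for small balls by Lemma~\ref{stab_lmm}.

Now choose a field of vertical covectors $\ell$ with $\ell(e)=1$ and $\ell(e')>0$. The plane $\im\nu$ meets the affine $3$-space $\{\ell=1\}$ in at most a line. The complement is connected, and its convex hull contains~$e$. It has the section $e'/\ell(e')$, which can be deformed linearly to $e$ near $C_0\cup C_1$. The loop lemma of convex integration (\cite[Section~2.4.1]{G}, \cite[Chapter~2]{S}) gives a smooth family of $1$-periodic loops $\gamma(z,t,\cdot)$ in this complement, with mean~$e$ and constant near $C_0\cup C_1$. Put
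$$y_t(z)=te+\frac1n\int_0^{nt}\big(\gamma(z,t,\tau)-e\big)d\tau.$$
Then $y_t-te$, $d_zy_t$, and $\partial_ty_t-\gamma(z,t,nt)$ are $O(1/n)$. So for large $n$ the graphs of the $y_t$ are symplectic, $\cF_J(y_t)$ is nowhere zero for $0<t<1$, and $\partial_ty_t$ is not in its image.

The displacement $y_t-te$ is a small section of the complement $\ker\ell$ to~$T\widehat N$. The new family is therefore the image of the old one under a fiber-preserving diffeomorphism which is the identity near $C_0\cup C_1$. We use this diffeomorphism to change coordinates. Condition \eqref{tame_e} persists because the leaves have moved by a $C^1$-small amount.
\end{proof}

By \eqref{real_e}, $N^{\circ}$ is totally real. Choose an involution $\io$ of a neighborhood of $N^{\circ}$ with fixed set $N^{\circ}$ and $d\io=-1$ on $J(TN^{\circ})$. There is a fibered structure $J^{\io}$ near $N^{\circ}$ such that
$$J^{\io}=J\textnormal{ along }N^{\circ},\qquad\io_*J^{\io}=-J^{\io}.$$
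Indeed, along $N^{\circ}$ the distributions $V$ and $\io_*V$ are complex and meet in~$\C e$, so they are transverse nearby. The complex structures preserving both form a smooth fiber bundle with the involution $J'\mapsto-\io_*J'$. Extend $J|_{N^{\circ}}$ to a section of this bundle. Then take the midpoint between this section and its image, with respect to an invariant metric on the fibers.

Call an arc in $N^{\circ}$ \textsf{extendable} if it is the image of the real diameter under an immersed $J^{\io}$-holomorphic disk.

\begin{lmm}\label{arc_lmm}
There are arbitrarily $C^{\infty}$-small functions $h$ on $\widehat N$ such that $t+t^2(1-t)^2h$ is nonconstant on every extendable arc.
\end{lmm}

\begin{proof}
Consider the $J^{\io}$-holomorphic maps $w$ from the unit disk to a fixed compact set such that $w((-1,1))\subset N^{\circ}$, $|dw|\le m$, and $|dw(0)|\ge1/m$. By elliptic regularity, their restrictions $\gamma$ to $[-\frac12,\frac12]$ form a $C^{\infty}$-compact set. It is a finite union of compact sets~$\cK$, for each of which there is a smooth function $x$ on $\widehat N$ with $(x\circ\gamma)'(0)\neq0$ for all $\gamma\in\cK$. Countably many such $\cK$ contain a subarc of every extendable arc.

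The set of $h$ for which our function is nonconstant on all $\gamma\in\cK$ is open. To see that it is dense, add $n^{-l}\sin(nx)$ to~$h$. This term tends to $0$ in $C^{l-1}$ as $n\to\infty$. Its contribution to the derivative of order $l+1$ along $\gamma$ has size at least $n/C$ at some point near~$0$, while the other contributions are bounded uniformly over~$\cK$. Baire's theorem completes the proof.
\end{proof}

We replace the coordinate $t$ by such a function. This does not change $N$, the fibration, or the coordinates to first order along $C_0\cup C_1$. So \eqref{tame_e}--\eqref{real_e} still hold, and now
\begin{equation}\label{arc_e}
\textnormal{no leaf contains an extendable arc.}
\end{equation}

Finally, we interpolate between $J$ and $J^{\io}$ through fibered structures. Since $J^{\io}-J=O(|v|)$ locally along~$N^{\circ}$, cutting off in sufficiently thin neighborhoods of $N^{\circ}$ gives structures $J^{k,s}$ on~$X$, for $k\ge1$ and $s\in[0,1]$, such that
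\begin{equation}\label{Jks_e}
J^{k,0}=J,\qquad J^{k,1}=J^{\io}\textnormal{ near }N^{\circ},\qquad
|J^{k,s}-J|\le\min\big(1/k,\,|t(1-t)|\,|v|^{1/2}\big).
\end{equation}
They are continuous, smooth off $C_0\cup C_1$, fibered near~$\widehat N$, and equal to $J$ outside a small neighborhood of~$N$. We consider only large~$k$, so that they are uniformly tame.

\subsection{Curves near the family}\label{rigid_subs}

By \eqref{real_e}, the homomorphisms $\ze$ on $C_0$ and $C_1$ extend to complex homomorphisms $\ze:V\lra K$ over $\widehat N$ with
\begin{equation}\label{pos_e}
\ze(e)=0,\qquad\lr{\ze,\nu}>0,
\end{equation}
since these conditions are convex and nonempty at each point. From now on $\ze$ denotes such an extension. Extending the splittings too, we obtain model operators $D_t$ for $(e,\ze)$ on all leaves, agreeing with the given ones at $t=0,1$.

Extend $\nu$ to an anti-linear homomorphism $T$ near~$\widehat N$. For a real function~$c$, let
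$$J[c]=\big(j,\,I,\,\eta-t(1-t)T+cT\big).$$
Then $J=J[t(1-t)]$, and all leaves are $J[0]$-holomorphic. By \eqref{tame_e} and convexity, the structures $J[c]$ with $c$ between $0$ and $t(1-t)$ are uniformly tame near~$\widehat N$.

The normal operator of $J[0]$ along $C_t$ annihilates~$e$. By \eqref{ends_e}, it equals $D_t$ for $t=0,1$, so its difference from $D_t$ is divisible by $t(1-t)$. After adding to $T$ a term vanishing along~$\widehat N$, we may thus assume that it equals $D_t$ for all~$t$.

The next statement involves no derivatives of~$c$. This is what allows us to cut off at an arbitrarily small scale.

\begin{prp}\label{rigid_prp}
For every $A>0$ there is $\de>0$ with the following property. Suppose $y=(t,v):\Sigma\lra\R^4$ is smooth and uniformly within $\de$ of $s_0e$ for some $s_0\in[-r/2,1+r/2]$. Suppose $c:\Sigma\lra[-1,1]$ is continuous and
\begin{equation}\label{ineq_e}
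\big|\cF_{J[0]}(y)+cT\big|\le A|c|\,|v|^{1/2}\big(1+|dy|\big).
\end{equation}
If $c$ does not change sign, or if $c=\chi t(1-t)$ with $0\le\chi\le1$, then $c=0$ and the graph of $y$ is a leaf.
\end{prp}

\begin{proof}
Let $s=\int_{\Sigma}t\si$ and $\xi=y-se$. Then $|v|\le|\xi|\le2\de$. Expanding \eqref{ineq_e} along $C_s$ gives
\begin{equation}\label{lin_e}
\big|D_s\xi+c\nu|_{C_s}\big|\le C|\xi|\big(|\xi|+|d\xi|\big)+C\de^{1/2}|c|\big(1+|d\xi|\big).
\end{equation}
The kernel of $D_s$ is $\R e$, and $dt(\xi)$ has mean zero. For small~$\de$, elliptic estimates therefore give, uniformly in~$s$,
\begin{equation}\label{ell_e}
\|\xi\|_{W^{1,p}}\le C\|c\|_p,\qquad p=4/3,\,2.
\end{equation}

Suppose $c$ does not change sign, and let $m=\|c\|_1$. Since $|c|\le1$, we have $\|c\|_p\le m^{1/p}$. We pair \eqref{lin_e} with $\ze$ and integrate. By \eqref{cok_e}, \eqref{pos_e}, and \eqref{ell_e} with $p=2$,
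$$m\le C\|\xi\|_2\|\xi\|_{W^{1,2}}+C\de^{1/2}\big(m+\|c\|_2\|d\xi\|_2\big)
\le C\|\xi\|_2\,m^{1/2}+C\de^{1/2}m.$$
By \eqref{ell_e} with $p=4/3$ and the Sobolev embedding, $\|\xi\|_2\le Cm^{3/4}$. Also $\|\xi\|_2\le2\de$. Together these give $\|\xi\|_2\le C\de^{1/3}m^{1/2}$, and hence $m\le C\de^{1/3}m$. For small $\de$ this forces $c=0$, and then $\xi=0$.

It remains to show that $c=\chi t(1-t)$ cannot change sign. If it does, $t$ takes the value $0$ or~$1$. The two cases are symmetric, so assume the first; then $|s|\le2\de$. For small~$\de$, \eqref{lin_e}, \eqref{M_e}, and \eqref{nu_e} give
$$\|\xi\|_{\infty}\le\tfrac14\|c\|_{\infty}\le\tfrac12\big(|s|+\|\xi\|_{\infty}\big).$$
So $\|\xi\|_{\infty}\le|s|$. Hence $t$ does not change sign, and neither does~$c$.
\end{proof}

\subsection{Cancellation}

Let $\varrho$ be the distance from $y$ to the segment $[0,1]e$. For small $\ep>0$, choose smooth functions $\chi_{\ep},\chi_{\ep}'$ of $y$ with values in $[0,1]$ such that
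$$\chi_{\ep}=0\textnormal{ if }\varrho\le\ep,\qquad\chi_{\ep}=1\textnormal{ if }\varrho\ge2\ep,\qquad
\chi_{\ep}'=0\textnormal{ if }\varrho\le3\ep,\qquad\chi_{\ep}'=1\textnormal{ if }\varrho\ge4\ep.$$
Define
$$J_{k,\ep}=\begin{cases}J[\chi_{\ep}t(1-t)],&\textnormal{where }\varrho\le3\ep;\\
J^{k,\chi_{\ep}'},&\textnormal{elsewhere}.\end{cases}$$
These structures are smooth and uniformly tame, and they equal $J$ near~$Z$. As $\ep\to0$, they converge to $J^{k,1}$ locally uniformly on $X-N$.

\begin{prp}\label{limit_prp}
Fix $k$. If $J_{k,\ep}$-curves $S_{\ep}$ of bounded area converge to $S$ along a sequence $\ep\to0$, then $S$ is the sum of finitely many leaves in $N^{\circ}$ and a closed $J^{k,1}$-holomorphic current.
\end{prp}

\begin{proof}
Write $S=S'+S''$, where $S'$ is the restriction of $S$ to~$N^{\circ}$. The current $S''$ is $J^{k,1}$-holomorphic. This follows from Lemma~\ref{cpt_lmm} on $X-N$, and from the positivity of $\om$ on $C_0\cup C_1$. Almost all tangent planes of $S'$ lie in~$TN^{\circ}$.

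\textit{Step 1: $S'$ is tangent to the leaves.}
Along $N^{\circ}$, define a $2$-form by
$$\Theta\big((w,h),(w',h')\big)=\Re\big(\ze(h')(w)-\ze(h)(w')\big),$$
and extend it smoothly. It has type $(2,0)+(0,2)$ for $J[0]$ along~$N^{\circ}$. It vanishes on $TN^{\circ}$ because $\ze(e)=0$. For a unit vector $x=(w,h)$ at a point of $N^{\circ}$ and $0\le c\le1$, \eqref{pos_e} gives
\begin{equation}\label{Th_e}
\Theta(x,J[c]x)=2c\,\Re\big(\textnormal{i}\,\ze(\nu(w))(w)\big)\ge c|w|^2/C.
\end{equation}
For any smooth form $\Theta'$ of type $(2,0)+(0,2)$ for~$J[0]$,
\begin{equation}\label{Th2_e}
\big|\Theta'(x,J[c]x)\big|\le Cc|w|.
\end{equation}

Let $\vph\ge0$ be a compactly supported smooth function on~$N^{\circ}$. Let $\vph_{\rho}$ be its product with a cutoff in $v$ which equals $1$ at $v=0$ and is supported in $|v|\le\rho$. On this support, $J_{k,\ep}$ differs by $O(\rho^{1/2})$ from $J[c]$ at the corresponding point of~$N^{\circ}$, where $c=\chi_{\ep}t(1-t)\ge0$. Let $w$ denote the horizontal part of a unit tangent vector of~$S_{\ep}$. By~\eqref{Th_e},
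$$\limsup_{\ep\to0}\int_{S_{\ep}}\vph_{\rho}\,c|w|^2\le C\,S(\vph_{\rho}\Theta)+C\rho^{1/2}.$$
As $\rho\to0$, the right-hand side tends to $CS'(\vph\Theta)=0$. By \eqref{Th2_e} and the Cauchy-Schwarz inequality,
$$S'(\vph\Theta')=\lim_{\rho\to0}S(\vph_{\rho}\Theta')=0.$$
So the tangent planes of $S'$ are $J[0]$-complex. The only such plane in $TN^{\circ}$ is the tangent plane of the leaf.

\textit{Step 2: $S'$ has no boundary in $N^{\circ}$.}
We use reflection, as is classical for analytic curves~\cite{A}. Since $\io$ fixes $N^{\circ}$ pointwise, near $N^{\circ}$ we have
$$Q\equiv S-\io_*S=S''-\io_*S''.$$
The first expression shows that $Q$ is closed. The second shows that it is $J^{\io}$-holomorphic and that its support contains that of~$S''$. Outside a discrete set, the support of $Q$ is thus an embedded $\io$-invariant $J^{\io}$-holomorphic surface.

Near a point of $N^{\circ}$ on this surface, $\io$ acts as the reflection of a disk, and the intersection with $N^{\circ}$ is an extendable arc~$\gamma$. By the constancy theorem, $S''$ has constant multiplicity on each half of the disk. So locally
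$$\partial S'=-\partial S''=m[\gamma]$$
for an integer~$m$. By Step~1, $\partial S'(\vph\,dt)=S'(d\vph\wedge dt)=0$ for all test functions~$\vph$. Since $t$ is not constant on $\gamma$ by~\eqref{arc_e}, we get $m=0$. Thus, in $N^{\circ}$, the flat $1$-chain $\partial S'$ is supported on a discrete set. It therefore vanishes there \cite[4.1.20]{F}.

\textit{Step 3: conclusion.}
A compactly supported $2$-form $h\si$ on $N^{\circ}$ with zero integral over every leaf is leafwise exact. By Steps~1 and~2, $S'$ annihilates it. Hence $S'$ is the integral of the leaves against a finite positive measure on~$(0,1)$. Since $S'$ is integer rectifiable, this measure is a finite sum of point masses with integer weights. In particular, $S'$ is closed in~$X$, and so is~$S''$.
\end{proof}

By \eqref{Jks_e}, every $J_{k,\ep}$-holomorphic graph near $\widehat N$ satisfies \eqref{ineq_e} with $c=\chi_{\ep}t(1-t)$ and a constant $A$ independent of $k$ and~$\ep$. Let $\de$ be as in Proposition~\ref{rigid_prp}. We claim that, for some large $k$ and all small~$\ep$, every curve in $\cC_E(J_{k,\ep})$ either belongs to $\cC_E(J)-\{C_0,C_1\}$ or lies within $\de$ of a single leaf in~$N$.

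If not, for each $k$ take a limit $S^k$ of curves violating the claim, as $\ep\to0$. Then pass to a limit of the $S^k$ as $k\to\infty$. Since $J^{k,1}\to J$ uniformly, Proposition~\ref{limit_prp} shows that this limit is a sum of leaves in $N$ and of $J$-curves. It has area at most $E$ and nonpositive Chern number. So, as in Lemma~\ref{stab_lmm}, these $J$-curves lie in $\cC_E(J)$. The leaves and the curves of $\cC_E(J)-\{C_0,C_1\}$ are pairwise disjoint, and the support of the limit is connected. The support is thus a single leaf or a single curve of $\cC_E(J)-\{C_0,C_1\}$. Curves violating the claim come arbitrarily close to it in the Hausdorff distance. This is impossible in the first case by definition, and in the second because $J_{k,\ep}=J$ near~$Z$.

Fix such $k$ and~$\ep$. A curve of $\cC_E(J_{k,\ep})$ within $\de$ of a leaf has degree $1$ over~$\Sigma$, because $E<2\om(C_0)$. By Lemma~\ref{graph_lmm} and Proposition~\ref{rigid_prp}, it is a leaf on which $\chi_{\ep}=0$. Thus
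$$\cC_E(J_{k,\ep})=\big(\cC_E(J)-\{C_0,C_1\}\big)\cup\big\{C_t:\chi_{\ep}(te)=0\big\}.$$

It remains to remove these leaves. They lie in the open set
$$W=\big\{\varrho<2\ep,~|v|<\ep\big\}.$$
On $W$ we have $\chi_{\ep}t(1-t)\le0$, since $\chi_{\ep}$ vanishes at the points of $W$ with $0\le t\le1$. Let $\psi\ge0$ be a cutoff equal to $1$ on $W$ and supported in $\{\varrho<3\ep\}$. For small $\mu>0$, define a tame structure by
$$J_{\mu}'=J\big[\chi_{\ep}t(1-t)-\mu\psi\big]\quad\textnormal{where }\varrho\le3\ep,\qquad
J_{\mu}'=J_{k,\ep}\quad\textnormal{elsewhere}.$$
By Lemma~\ref{stab_lmm}, for small $\mu$ every curve of $\cC_E(J_{\mu}')$ either belongs to $\cC_E(J)-\{C_0,C_1\}$ or lies in $W$ within $\de$ of a leaf. In the second case it is a graph satisfying \eqref{ineq_e} with $c<0$, which Proposition~\ref{rigid_prp} excludes. So $J'=J_{\mu}'$ satisfies
$$\cC_E(J')=\cC_E(J)-\{C_0,C_1\}.$$
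This proves Theorem~\ref{cancel_thm}, and with it Theorems~\ref{main_thm} and~\ref{enum_thm}.

\begin{thebibliography}{99}

\bibitem{A} H.~Alexander, {\it Continuing $1$-dimensional subvarieties}, Math.~Ann.~191 (1971), 143--144.

\bibitem{BS} S.~Bai and M.~Swaminathan, {\it Bifurcations of embedded curves and towards an extension of Taubes' Gromov invariant to Calabi-Yau $3$-folds}, arXiv:2106.01206.

\bibitem{Bo} E.~Bombieri, {\it Regularity theory for almost minimal currents}, Arch.~Rational Mech.~Anal.~78 (1982), 99--130.

\bibitem{DSS} C.~De~Lellis, E.~Spadaro, and L.~Spolaor, {\it Regularity theory for $2$-dimensional almost minimal currents III: blowup}, J.~Differential Geom.~116 (2020), 125--185.

\bibitem{DIW} A.~Doan, E.~Ionel, and T.~Walpuski, {\it The Gopakumar-Vafa finiteness conjecture}, arXiv:2103.08221.

\bibitem{DW} A.~Doan and T.~Walpuski, {\it Castelnuovo's bound and rigidity in almost complex geometry}, arXiv:1809.04731.

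\bibitem{DS} F.~Duzaar and K.~Steffen, {\it Optimal interior and boundary regularity for almost minimizers to elliptic variational integrals}, J.~Reine Angew.~Math.~546 (2002), 73--138.

\bibitem{EM} Y.~Eliashberg and N.~Mishachev, {\it Introduction to the $h$-Principle}, AMS, 2002.

\bibitem{F} H.~Federer, {\it Geometric Measure Theory}, Springer, 1969.

\bibitem{FHS} A.~Floer, H.~Hofer, and D.~Salamon, {\it Transversality in elliptic Morse theory for the symplectic action}, Duke Math.~J.~80 (1995), 251--292.

\bibitem{GV} R.~Gopakumar and C.~Vafa, {\it M-theory and topological strings~II}, hep-th/9812127.

\bibitem{G} M.~Gromov, {\it Partial Differential Relations}, Springer, 1986.

\bibitem{IP} E.~Ionel and T.~Parker, {\it The Gopakumar-Vafa formula for symplectic manifolds}, Ann.~of Math.~187 (2018), 1--64.

\bibitem{LP} J.~Lee and T.~Parker, {\it A structure theorem for the Gromov-Witten invariants of K\"ahler surfaces}, J.~Differential Geom.~77 (2007), 483--513.

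\bibitem{MS} D.~McDuff and D.~Salamon, {\it $J$-holomorphic Curves and Symplectic Topology}, 2nd ed., AMS, 2012.

\bibitem{OZ} Y.-G.~Oh and K.~Zhu, {\it Embedding property of $J$-holomorphic curves in Calabi-Yau manifolds for generic~$J$}, arXiv:0805.3581.

\bibitem{P} R.~Pandharipande, {\it Hodge integrals and degenerate contributions}, Comm.~Math.~Phys.~208 (1999), 489--506.

\bibitem{RT} T.~Rivi\`ere and G.~Tian, {\it The singular set of $1$-$1$ integral currents}, Ann.~of Math.~169 (2009), 741--794.

\bibitem{S} D.~Spring, {\it Convex Integration Theory}, Birkh\"auser, 1998.

\bibitem{T} C.~Taubes, {\it Counting pseudo-holomorphic submanifolds in dimension~$4$}, J.~Differential Geom.~44 (1996), 818--893.

\bibitem{W} C.~Wendl, {\it Transversality and super-rigidity for multiply covered holomorphic curves}, Ann.~of Math.~198 (2023), 93--230.

\bibitem{Z} A.~Zinger, {\it A comparison theorem for Gromov-Witten invariants in the symplectic category}, Adv.~Math.~228 (2011), 535--574.

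\end{thebibliography}
\end{document}
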